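\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}
\renewcommand{\O}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\bG}{\mathbf G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cc}{\mathfrak c}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\De}{\Delta}
\newcommand{\al}{\alpha}
\renewcommand{\phi}{\varphi}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\hTr}{\operatorname{hTr}}
\newcommand{\tr}{\operatorname{tr}}
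\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Mor}{\mathrm{Mor}}

\begin{document}

\title{Ennola duality and derived equivalences for blocks of arbitrary defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Ennola duality for finite reductive groups comes from a derived equivalence. This holds for all defect groups and for all primes $\ell$ other than the defining characteristic. For example, every $\ell$-block of $GU_n(q)$ is derived equivalent to a block of $GL_n(q')$, for all primes $q'$ in a suitable arithmetic progression. More generally, the blocks in a Lusztig series with connected centralizer are determined, up to derived equivalence, by the $\ell$-adic root datum of the centralizer and the outer action of Frobenius on it modulo a power of $\ell$. The proofs use the categorical trace theorem of Eteve and Zhu to place the blocks in an $\ell$-adic family of algebras built from Soergel bimodules.
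\end{abstract}

\maketitle

\section{Introduction}

Let $\ell$ be a prime, and let $\O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$. All blocks and equivalences are over $\O$.

\subsection{Brou\'e's conjecture and blocks of arbitrary defect}
Much of modular representation theory is organized around the following statement \cite{Br}.

\medskip\noindent
{\bf Brou\'e's conjecture.} {\em If a block has abelian defect groups, then its derived category is equivalent to that of its Brauer correspondent.}
\medskip

The hypothesis on defect groups cannot be dropped. One may still ask how far local data determine the derived category of an arbitrary block. The model answer is the following \cite{CR}.

\medskip\noindent
{\bf Theorem (Chuang--Rouquier).} {\em Two blocks of symmetric groups of the same weight are derived equivalent. For fixed $q$ prime to $\ell$, the same holds for unipotent blocks of the groups $GL_n(q)$.}
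\medskip

For the double covers of symmetric groups, Kleshchev and Livesey \cite{KL} constructed RoCK blocks, proved Brou\'e's conjecture for them, and proposed a description of all spin blocks up to derived equivalence. That description was established in \cite{ELV,BK,Kl}. Its counterpart for symmetric groups is \cite{EK}.

In these results the groups lie in one tower, and the equivalences are built from induction and restriction. However, groups with no such relation can have the same local structure. A special case of \cite[Theorem A]{BMO} is:

\medskip\noindent
{\bf Theorem (Broto--M\o ller--Oliver).} {\em If $-q$ and $q'$ generate the same closed subgroup of $\Z_\ell^\times$, then $SU_n(q)$ and $SL_n(q')$ have isomorphic $\ell$-fusion systems.}
\medskip

Here the defining characteristics may differ. The goal of this paper is to construct derived equivalences of this second kind, with no hypothesis on defect groups.

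\subsection{Ennola duality}
Let $\bG$ be a connected reductive group in characteristic $p\neq\ell$, with Frobenius endomorphism $F$ for an $\mathbb F_q$-structure. Write $G(q):=\bG^F$. On the cocharacter lattice, $F$ acts as $q\sigma$ for an automorphism $\sigma$ of the based root datum. The {\em Ennola dual} $G^-(q')$ is the finite reductive group with the same root datum and Frobenius $q'(-w_0\sigma)$, where $w_0$ is the longest element of the Weyl group. Thus $GU_n^-=GL_n$ and ${}^2E_6^-=E_6$, while $G^-=G$ if $w_0=-1$.

The substitution $q\mapsto-q$ matches the character theories of $G$ and $G^-$, see \cite{En,Ka,BMM}. Our first main result lifts this to derived categories.

\medskip\noindent
{\bf Theorem A.} {\em There are positive integers $N$ and $m$, with $m$ prime to $p\ell$, such that the following hold for every prime power $q'$.
\begin{enumerate}
\item[(i)] If $q'\equiv-q\pmod{\ell^N}$, then the sums of the unipotent blocks of $\O G(q)$ and of $\O G^-(q')$ are derived equivalent.
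\item[(ii)] If $q'\equiv-q\pmod{m\ell^N}$, then $\O G(q)$ is derived equivalent to a direct factor of $\O G^-(q')$.
\end{enumerate}}
\medskip

By Dirichlet's theorem, infinitely many primes $q'$ satisfy these congruences. So every block of $G(q)$ is derived equivalent to a block of an Ennola dual group. Bad primes $\ell$, including $\ell=2$, are allowed, and the center of $\bG$ may be disconnected. Already for $PGL_2$ one cannot replace `derived' by `Morita'.

For odd $\ell$, let $e$ be the order of $-q$ modulo $\ell$. The unipotent blocks of $GU_n(q)$ are labeled by the $e$-cores of partitions of $n$, see \cite{FS}. A block whose core has size $n-ed$ has {\em weight} $d$.

\medskip\noindent
{\bf Theorem B.} {\em Let $\ell$ be odd, and let $B$ be a unipotent block of $GU_n(q)$ of any weight $d$. For all prime powers $q'$ sufficiently close to $-q$ in $\Z_\ell$, the block $B$ is derived equivalent to the principal block of $GL_{ed}(q')$.}

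\subsection{The $\ell$-adic type of a Lusztig series}\label{SSType}
Let $s$ be an $F$-stable semisimple $\ell'$-element of the dual group $\bG^*$, and suppose that $C_{\bG^*}(s)$ is connected. This is automatic if $s=1$ or if $\bG$ has connected center. Let $e_s\in\O\bG^F$ be the Brou\'e--Michel idempotent \cite{BM}, and let $\bG_s$ be the group dual to $C_{\bG^*}(s)$.

\medskip\noindent
{\bf Theorem C.} {\em The algebra $\O\bG^Fe_s$ is Morita equivalent to the sum of the unipotent blocks of $\O\bG_s^F$.}
\medskip

If $C_{\bG^*}(s)$ is a Levi subgroup, this is due to Bonnaf\'e and Rouquier \cite{BoR}. Theorem C includes the isolated elements.

The {\em $\ell$-adic root datum} of a reductive group with cocharacter lattice $Y$ and Weyl group $W$ is the triple
$$
\mathbf D=\big(Y\otimes\Z_\ell,\ W,\ \{\Z_\ell\al^\vee\}\big),
$$
in which the line $\Z_\ell\al^\vee$ is attached to the reflection $s_\al$, cf.\ \cite{AG}. The {\em $\ell$-adic type} of $(\bG,F,s)$ is the $\ell$-adic root datum of $\bG_s$, together with the coset $WF\subseteq GL(Y\otimes\Z_\ell)$ of its Frobenius. The type does not record a Borel subgroup. In particular, $q\sigma$ and $(-q)(-w_0\sigma)$ define the same coset. Our second main result is:

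\medskip\noindent
{\bf Theorem D.} {\em For every $\ell$-adic root datum $\mathbf D$ and every $d\geq0$ there is an integer $N$ with the following property. For $i=1,2$, let $(\bG_i,F_i,s_i)$ be as above, in any defining characteristics other than $\ell$, with $|C_{\bG_i^*}(s_i)^{F_i}|_\ell\leq\ell^d$. Suppose that the root data of the two $\ell$-adic types can be identified with $\mathbf D$ so that the two Frobenius cosets agree modulo $\ell^N$. Then
$$
\O\bG_1^{F_1}e_{s_1}\ \sim_\der\ \O\bG_2^{F_2}e_{s_2}.
$$
If the identifications match the simple reflections and make the two Frobenius maps themselves congruent modulo $\ell^N$, then the algebras are Morita equivalent.}
\medskip

For example, for odd $\ell$ the unipotent blocks of $Sp_{2n}(q)$ are Morita equivalent to those of $SO_{2n+1}(q)$. Also, the Morita class of the sum of the unipotent blocks of $G(q)$ is an $\ell$-adically locally constant function of $q$.

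\subsection{The scheme of the proof}
In \S\ref{SSBim} we attach an $\O$-algebra $E(\phi)$ to every suitable automorphism $\phi$ of a completed group algebra of $Y$. The definition is purely algebraic, and $\phi$ need not be a Frobenius map. Writing $e_1$ for the sum of the unipotent block idempotents, Theorem A(i) is the following chain:
\begin{align}
\O G(q)e_1&\sim_\der E(w_0q\sigma)&&\text{(Theorem \ref{TTilting})}\label{EChain1}\\
&=E\big((-q)(-w_0\sigma)\big)\notag\\
&\cong E\big(q'(-w_0\sigma)\big)&&\text{(Proposition \ref{PCont}, Lemma \ref{LHigman})}\label{EChain2}\\
&\sim_\Mor\O G^-(q')e_1&&\text{(Theorem \ref{TTilting}).}\notag
\end{align}

The main external input is Theorem \ref{TEZ}, due to Eteve \cite{Et1,Et2} and Zhu \cite{Zhu}. It identifies perfect complexes over $\O\bG^F$ with the trace of Frobenius on the monodromic Hecke category. In characteristic zero this point of view goes back to Ben-Zvi and Nadler \cite{BN} and Lusztig \cite{Lu}. Our description of tilting objects by bimodules follows Soergel, Bezrukavnikov--Yun and Bezrukavnikov--Riche \cite{So,BY,BeR}. The passage from $\bG$ to $\bG_s$ in Theorem C is the endoscopy argument of Lusztig and Yun \cite{LY}, and we claim no originality for that strategy. The idea of treating $q$ as a parameter in block theory is developed in \cite{BMM,Ro}.

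The new steps are (\ref{EChain1}) and (\ref{EChain2}). A trace does not change when Frobenius is composed with an inner automorphism. Conjugation by the standard object of $w_0$ is inner, and it preserves tilting objects. This produces a tilting complex whose endomorphism algebra plays the role of a block of the non-existent group $G^-(-q)$. Rigidity of orders then identifies this algebra with one coming from an actual group.

We do not determine the best $N$. In particular, we do not prove Theorem A under the weaker hypothesis of Broto, M\o ller and Oliver. We do not show that our equivalences are splendid. Suzuki and Ree groups are not treated.

\section{Background material}

\subsection{Basic notation}\label{SSNot}
\begin{enumerate}
\item[$\bullet$] An {\em order} is an $\O$-algebra which is free of finite rank over $\O$.
\item[$\bullet$] $\mathbf T\subseteq\mathbf B=\mathbf T\mathbf U$ are an $F$-stable maximal torus and Borel subgroup of $\bG$.
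\item[$\bullet$] $Y$ is the cocharacter lattice of $\mathbf T$, and $Y_\ell:=Y\otimes\Z_\ell$. The roots and positive roots are $\Phi\supseteq\Phi^+$, with coroots $\al^\vee\in Y$.
\item[$\bullet$] $(W,S)$ is the Weyl group, $|w|$ is the length of $w$, and $\al_s$ is the simple root of $s\in S$. For $I\subseteq S$, the longest element of $\langle I\rangle$ is $w_I$.
\item[$\bullet$] $\cc$ is a $W$-orbit of homomorphisms $\chi:Y\to\O^\times$ of finite order prime to $p\ell$.
\end{enumerate}
Fix a compatible system of roots of unity in $\overline{\mathbb F}_p$. The orbits $\cc$ then correspond to the geometric conjugacy classes of semisimple $\ell'$-elements of $\bG^*$. For $F$-stable $\cc$, let $e_\cc\in\O\bG^F$ be the sum of the Brou\'e--Michel idempotents of the rational classes in $\cc$. There are finitely many such $\cc$, and $\sum e_\cc=1$.

Set
$$
R:=\prod_{\chi\in\cc}\O[[Y_\ell]],\qquad e^y:=\big(\chi(y)[y]\big)_{\chi\in\cc}\quad(y\in Y),
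$$
and let $1_\chi$ be the identity of the factor $\chi$. Thus $R$ is the completion of $\O[Y]$ at a $W$-orbit of maximal ideals, and $W$ acts by $w(e^y)=e^{wy}$. The ring $Z:=R^W$ is complete local Noetherian, with finite residue field, and $R$ is finite over it.

The element $a_\al:=e^{\al^\vee}-1$ is not a zero divisor. Its $\chi$-component is a unit if and only if $\chi(\al^\vee)\neq1$. We write $a_s:=a_{\al_s}$, and note that $s(f)\equiv f\pmod{a_s}$ for all $f\in R$.

Let $R_w$ be the left module $R$ with right action $r\cdot f=r\,w(f)$. If $wy\neq y$, then $e^y-e^{wy}$ is not a zero divisor. Hence, for bimodule homomorphisms,
\begin{equation}\label{EHomRw}
\Hom(R,R_w)=0\qquad(w\neq1).
\end{equation}

\subsection{Twisted traces}\label{SSTr}
All categories here are small, $\O$-linear and idempotent complete. Let $\mathbf{St}$ be the $\infty$-category of stable $\infty$-categories, $\mathbf{Add}$ that of additive $\infty$-categories, and $\mathbf{Add}_1\subset\mathbf{Add}$ that of ordinary additive categories. Each has a tensor product which preserves colimits in each variable.

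Let $\cA$ be a monoidal category of one of these three kinds, with a monoidal autoequivalence $\theta$. Let $\cA_\theta$ be the regular bimodule with the right action twisted by $\theta$. The {\em trace} is
$$
\Tr(\cA,\theta):=\cA_\theta\otimes_{\cA\otimes\cA^{\rm rev}}\cA,
$$
the colimit of the twisted cyclic bar construction. It is generated by the image of the canonical functor $\tr:\cA\to\Tr(\cA,\theta)$.

If $P\in\cA$ is invertible, then $X\mapsto X\otimes P$ is an equivalence of bimodules $\cA_{\Ad(P)\theta}\to\cA_\theta$. This gives an equivalence
\begin{equation}\label{EInner}
\Tr(\cA,\Ad(P)\theta)\xrightarrow{\ \sim\ }\Tr(\cA,\theta),\qquad\tr X\mapsto\tr(X\otimes P).
\end{equation}

Now let $\cA$ be an ordinary monoidal category. Its {\em horizontal trace} $\hTr(\cA,\theta)$ has the same objects as $\cA$. Its morphisms from $X$ to $X'$ form the quotient of
\begin{equation}\label{EhTr}
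\bigoplus_{M\in\cA}\Hom_\cA\big(X\otimes\theta M,\ M\otimes X'\big)
\end{equation}
by the relations $(g\otimes1)f=f(1\otimes\theta g)$, for all $g:M\to M'$ and $f:X\otimes\theta M'\to M\otimes X'$. The composite of the classes of $f$ and $f'$ is the class of $(1\otimes f')(f\otimes1)$.

If $\cA$ is rigid, then the trace in $\mathbf{Add}_1$ is the idempotent completion of $\hTr(\cA,\theta)$. Indeed, both are universal among functors $t$ out of $\cA$ with natural isomorphisms $t(X\otimes\theta M)\cong t(M\otimes X)$ that are multiplicative in $M$, see \cite[\S3]{BPW}. Such a functor sends the class of $f:X\otimes\theta M\to M\otimes X'$ to
$$
t(X)\to t(X\otimes\theta M\otimes\theta M^\vee)\to t(M\otimes X'\otimes\theta M^\vee)\cong t(M^\vee\otimes M\otimes X')\to t(X').
$$

\begin{Proposition}\label{PFormal}
Let $\cH$ be a monoidal category in $\mathbf{St}$ with a monoidal autoequivalence $\theta$. Let $\cT\subseteq\cH$ be a full rigid monoidal subcategory, closed under $\theta$, finite sums and summands. Suppose that $\cT$ generates $\cH$ as a thick subcategory, and that $\Hom(T,T'[i])=0$ for $T,T'\in\cT$ and $i\neq0$. Then:
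\begin{enumerate}
\item[(i)] $\cH\simeq K^b(\cT)$;
\item[(ii)] $\Hom(\tr T,\tr T'[i])=0$ in $\Tr(\cH,\theta)$ for $T,T'\in\cT$ and $i>0$;
\item[(iii)] the objects $\tr T$, with their morphisms of degree zero, form a category equivalent to $\hTr(\cT,\theta)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The forgetful functor $\mathbf{St}\to\mathbf{Add}$ has a symmetric monoidal left adjoint $K^b$, see \cite[\S3]{LMRSW}. For $\mathcal C\in\mathbf{Add}$, the category $K^b(\mathcal C)$ is the thick subcategory generated by the representable objects among additive presheaves of spectra. The functor $\mathcal C\to K^b(\mathcal C)$ is fully faithful, and the objects of $\mathcal C$ have no extensions of positive degree in $K^b(\mathcal C)$. For ordinary $\mathcal C$ this is the usual category of bounded complexes.

By adjunction, the inclusion of $\cT$ extends to a monoidal $\theta$-equivariant functor $K^b(\cT)\to\cH$. By the vanishing assumption, it is an isomorphism on mapping spectra between objects of $\cT$. These objects generate both sides, so (i) holds. The same assumption shows that $\cT$ is an ordinary category.

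Let $\mathcal C$ be the trace of $(\cT,\theta)$ in $\mathbf{Add}$. Symmetric monoidal left adjoints commute with cyclic bar constructions. So $\Tr(\cH,\theta)\simeq K^b(\mathcal C)$, which gives (ii).

The inclusion $\mathbf{Add}_1\subset\mathbf{Add}$ has a left adjoint, which sends $\mathcal C$ to the idempotent completion of its homotopy category. This adjoint is also symmetric monoidal, since functors into an ordinary category form an ordinary category. So it sends $\mathcal C$ to the trace of $(\cT,\theta)$ in $\mathbf{Add}_1$. This gives (iii).
\end{proof}

\subsection{The monodromic Hecke category}\label{SSHecke}
Let $\cc$ be $F$-stable. Let $\cH=\cH_\cc$ be the {\em free monodromic Hecke category} of sheaves on $\mathbf U\backslash\bG/\mathbf U$, with coefficients in $\O$ and with $\ell'$-part of the monodromy in $\cc$. We refer to \cite{BY,BeR} for field coefficients, and to \cite{Et1} and \cite[\S4]{Zhu} for integral coefficients and general monodromy.

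This is a monoidal stable $\infty$-category under convolution $*$. Its unit $\one$ is, up to shift, the local system $R$ on $\mathbf T$ with monodromy $y\mapsto e^y$. The corresponding local system on $\mathbf Bw\mathbf B$, shifted by a further $|w|$, has $!$-extension $\De_w$ and $*$-extension $\nabla_w$. We take $\cH$ to be the thick subcategory generated by the $\De_w$. We use the following basic properties.

\begin{enumerate}
\item[(H1)] $\De_1=\nabla_1=\one$ and $\End(\one)=R$. We have $\Hom(\De_v,\nabla_w[i])=0$ unless $v=w$ and $i=0$. On $\De_w$ we have $\mathrm{id}*f=w(f)*\mathrm{id}$ for $f\in R$.
\item[(H2)] $\De_v*\De_w\cong\De_{vw}$ and $\nabla_v*\nabla_w\cong\nabla_{vw}$ if $|vw|=|v|+|w|$. The objects $\De_w$ and $\nabla_{w^{-1}}$ are mutually inverse.
\item[(H3)] For $s\in S$, the cone of the canonical map $\De_s\to\nabla_s$ is isomorphic to the cone $C_s$ of $a_s:\one\to\one$.
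\item[(H4)] $F_*$ is a monoidal autoequivalence of $\cH$. It permutes the $\De_w$ and the $\nabla_w$, and it acts on $\End(\one)$ by $e^y\mapsto e^{F(y)}$.
\end{enumerate}
Property (H3) expresses the cohomology of a punctured disc transverse to $\mathbf B$ in $\mathbf B\cup\mathbf Bs\mathbf B$. The monodromy around this disc is $e^{\pm\al_s^\vee}$.

An object is {\em $\De$-filtered} if it is an iterated extension of objects $\De_w$, with no shifts. We define {\em $\nabla$-filtered} objects in the same way. Let $\mathrm Y(w)\subset\bG/\mathbf U$ be the Deligne--Lusztig variety of $w$.

\begin{Theorem}[Eteve \cite{Et1,Et2}; Zhu {\cite[\S4]{Zhu}}]\label{TEZ}
There is an $\O$-linear equivalence
$$
\Tr(\cH,F_*)\simeq\Perf(\O\bG^Fe_\cc).
$$
Its composite $\ch$ with $\tr$, suitably shifted, sends $\De_w$ to $e_\cc R\Gamma_c(\mathrm Y(w),\O)[|w|]$. If $X$ is both $\De$-filtered and $\nabla$-filtered, then $\ch X$ is a projective module in degree zero.
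\end{Theorem}

The equivalence is usually stated for ind-completed categories, and we have passed to compact objects. No condition on $\ell\neq p$ or on the center of $\bG$ is needed.

\section{Soergel bimodules and tilting objects}

\subsection{The algebras $E(\phi)$}\label{SSBim}
For $\al\in\Phi$ define the $R$-bimodule
$$
B_\al:=\{(f,g)\in R\oplus R_{s_\al}\mid f\equiv g\pmod{a_\al}\},
$$
and put $B_s:=B_{\al_s}$. It is an extension of $R$ by $R_s$, so it is free on each side. Let $\cB$ be the monoidal category whose objects are the products $B_{s_1}\otimes_R\dots\otimes_RB_{s_r}$, with $r\geq0$, and whose morphisms are all bimodule homomorphisms. Let $\cS$ be its closure under finite sums and summands. These categories do not depend on $p$.

The compact group $GL(Y_\ell)\times\operatorname{Sym}(\cc)$ acts continuously on $R$. Let $\Gamma$ be the closed subgroup of the elements which permute the pairs $(s,a_sR)$, $s\in S$. Here $s$ is viewed as an automorphism of $R$. Call $\phi\in\Gamma$ {\em regular} if $\phi-w$ is injective on $Y_\ell$ for all $w\in W$.

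We have two kinds of examples.
\begin{enumerate}
\item[$\bullet$] If $\cc$ is $F$-stable, then $e^y\mapsto e^{F(y)}$ defines an element $F\in\Gamma$. Indeed, $e^{q\al^\vee}-1$ is a unit multiple of $a_\al$, as $q$ is prime to $\ell$ and to the order of $\chi$. It is regular, as $q>1$ and $w^{-1}\sigma$ has finite order.
\item[$\bullet$] If $I\subseteq S$ is a union of connected components of the Coxeter graph, then $w_I\in\Gamma$. Indeed, $w_I$ permutes the simple coroots up to sign. The element $w_IF$ is again regular.
\end{enumerate}

An element $\phi\in\Gamma$ acts on bimodules by transport of structure. The map $(f,g)\mapsto(\phi f,\phi g)$ identifies the transport of $B_s$ with $B_{\phi(s)}$. So $\Gamma$ acts on $\cB$ and $\cS$ by monoidal functors. For $w\in W$, transport of structure is the monoidal functor $R_w\otimes_R-\otimes_RR_{w^{-1}}$.

Let $B_0$ be the direct sum of all products $B_{s_1}\otimes\dots\otimes B_{s_r}$ with $r\leq|w_0|$. Define
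$$
E(\phi)=E_\cc(\phi):=\End_{\hTr(\cS,\phi)}(B_0)^{\rm op}.
$$
Since $\cS$ consists of summands of sums of objects of $\cB$, we may restrict $M$ to $\cB$ in (\ref{EhTr}) and in its relations. The algebra $E(\phi)$ commutes with enlarging $\O$.

\subsection{Tilting objects}
Using (H3), let $T_s\in\cH$ be the fiber product of $\nabla_s$ and $\one$ over $C_s$. There are distinguished triangles
\begin{equation}\label{ETs}
\De_s\to T_s\to\one\qquad\text{and}\qquad\one\to T_s\to\nabla_s.
\end{equation}
Let $\cT\subset\cH$ be the closure under finite sums and summands of the products $T_{s_1}*\dots*T_{s_r}$. Let $T_0$ be the sum of these products with $r\leq|w_0|$.

\begin{Lemma}\label{LTilt}
\begin{enumerate}
\item[(i)] The functor $T_s*-$ preserves $\De$-filtered objects and $\nabla$-filtered objects.
\item[(ii)] $T_0$ generates $\cH$, and $\Hom(T,T'[i])=0$ for $T,T'\in\cT$ and $i\neq0$.
\item[(iii)] An object which is both $\De$-filtered and $\nabla$-filtered lies in $\cT$.
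\item[(iv)] $\cT$ is rigid. It is stable under $F_*$, and under $\Ad(\De_{w_I})$ for every union $I$ of connected components of $S$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Convolve $\De_w$ with the first triangle in (\ref{ETs}) if $|sw|>|w|$, and with the second otherwise. By (H2), in both cases $T_s*\De_w$ has a filtration with factors $\De_w$ and $\De_{sw}$. For $\nabla_w$ exchange the two triangles.

(ii) By the proof of (i), the product along a reduced word for $w$ is filtered by one copy of $\De_w$ and some $\De_v$ with $|v|<|w|$. So $T_0$ generates $\cH$. The vanishing follows from (i) and (H1).

(iii) By (ii), $\cH\simeq K^b(\cT)$, as in the proof of Proposition \ref{PFormal}(i). Represent the given object by a complex $X$ over $\cT$. By (H1), $\Hom(T,X[i])=0=\Hom(X,T[i])$ for $T\in\cT$ and $i>0$. If the last term $X^n$ has $n>0$, then $\Hom(X^n,X[n])=0$ shows that the last differential is split surjective, so we can remove this term. Terms of negative degree are removed dually.

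(iv) The category $\cH$ is rigid, being generated by invertible objects. Taking duals exchanges $\De_w$ and $\nabla_{w^{-1}}$, so it preserves $\cT$ by (iii). The same argument applies to $F_*$.

In the braid group, conjugation by the lift of $w_I$ permutes the standard generators. So (H2) gives
$$
\Ad(\De_{w_I})\De_w\cong\De_{w_Iww_I}\qquad\text{and}\qquad\Ad(\De_{w_I})\nabla_w\cong\nabla_{w_Iww_I}.
$$
Now apply (iii) once more.
\end{proof}

\subsection{The Soergel functor}
We need Soergel's functor together with its monoidal structure and its compatibility with $F$. Both come from the Whittaker model, as in \cite{BY,BeR}.

\begin{Lemma}\label{LV}
There is an exact monoidal functor $\V$ from $\cH$ to the derived category of $R$-bimodules over $\O$ such that:
\begin{enumerate}
\item[(i)] $\V$ induces the identity on $\End(\one)=R$;
\item[(ii)] $\V(\De_w)\cong R_w\cong\V(\nabla_w)$ and $\V(T_s)\cong B_s$;
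\item[(iii)] $\V\circ F_*\cong F\circ\V$ as monoidal functors, where $F$ acts on bimodules by transport of structure.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathbf U^-$ be opposite to $\mathbf U$. An $F$-stable pinning gives a homomorphism $\psi:\mathbf U^-\to\mathbb G_a$ which commutes with $F$ and is non-trivial on each simple root subgroup. Let $\mathcal L$ be a non-trivial Artin--Schreier sheaf. Let $\mathcal W$ be the category of free monodromic sheaves of class $\cc$ on $\bG/\mathbf U$ which are $(\mathbf U^-,\psi^*\mathcal L)$-equivariant on the left.

For $w\neq1$, the group $\mathbf U^-\cap w\mathbf Uw^{-1}$ contains a simple root subgroup. So only the open stratum $\mathbf U^-\mathbf B/\mathbf U\cong\mathbf U^-\times\mathbf T$ carries such sheaves. Restriction to $\mathbf T$ is therefore an equivalence $\mathcal W\simeq\Perf(R)$. Let $\Xi\in\mathcal W$ correspond to $R$.

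Convolution makes $\mathcal W$ a right $\cH$-module. Exact $\O$-linear endofunctors of $\Perf(R)$ are given by complexes of bimodules. So we get a monoidal functor $\V(X)=R\Hom(\Xi,\Xi*X)$, and it satisfies (i).

The functor $F_*$ acts compatibly on $\cH$ and $\mathcal W$. It fixes $\Xi$ up to isomorphism and acts on $\End(\Xi)=R$ by $F$. Conjugation by this autoequivalence of $\Perf(R)$ is transport of structure, which gives (iii).

Let $s\in S$. The stalk of $\Xi*\De_s$ at the identity is an integral over the non-identity points of the root subgroup of $-\al_s$. It equals $R\Gamma_c(\mathbb G_m,\mathcal L\otimes\mathcal K)[1]$, where $\mathcal K$ is the tame rank one $R$-local system with monodromy $e^{\pm\al_s^\vee}$. This is the complex of a Gauss sum, so it is free of rank one and lies in degree zero. By (H1), $\V(\De_s)\cong R_s$. The formulas for $\V(\De_w)$ and $\V(\nabla_w)$ now follow from (H2).

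Finally, $\V(C_s)=R/a_sR$ by (i). The map $\V(\nabla_s)\to\V(C_s)$ is surjective, since its fiber $\V(\De_s)$ lies in degree zero. A surjection of left modules $R_s\to R/a_sR$ is the natural one up to a unit, and units lift to $R$. Hence $\V(T_s)\cong R\times_{R/a_sR}R_s=B_s$.
\end{proof}

We write $\Hom_{-R}$ for homomorphisms of right modules.

\begin{Proposition}\label{PSoergel}
The functor $\V$ restricts to a monoidal equivalence $\cT\simeq\cS$. For $M,M'\in\cB$, the $Z$-module $\Hom_\cB(M,M')$ is a direct summand of $\Hom_{-R}(M,M')$.
\end{Proposition}

\begin{proof}
Let $X$ be $\nabla$-filtered. Then $\V X$ is a bimodule filtered by the $R_w$. We claim that
\begin{equation}\label{EFF}
\Hom(\one,X)\to\Hom(R,\V X)
\end{equation}
is bijective, and that evaluation at $1$ embeds $\Hom(\one,X)$ in $\V X$ with projective cokernel as a left $R$-module.

For $X=\nabla_w$ this holds by (H1), (\ref{EHomRw}) and Lemma \ref{LV}. On extensions of $\nabla$-filtered objects, $\Hom(\one,-)$ and $\V$ are exact, and $\Hom(R,\V-)$ is left exact. So both assertions pass to extensions, by the snake lemma.

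Now let $T,T'$ be products of objects $T_s$. By Lemma \ref{LTilt}(i), the object $X:=T'*T^\vee$ is $\nabla$-filtered. Monoidal functors preserve duals, so $\V X=\Hom_{-R}(\V T,\V T')$, and (\ref{EFF}) is the map $\Hom(T,T')\to\Hom(\V T,\V T')$. Since $\V(T_s)\cong B_s$, both statements follow.
\end{proof}

\section{Tilting complexes for finite reductive groups}

\subsection{The complexes $P_I$}
Let $\cc$ be $F$-stable, and let $I$ be a union of connected components of $S$, possibly empty. Define
$$
P_I:=\ch(T_0*\De_{w_I})\in\Perf(\O\bG^Fe_\cc).
$$

\begin{Theorem}\label{TTilting}
The algebra $E(w_IF)$ is an order, and $P_I$ is a tilting complex with $\End(P_I)^{\rm op}\cong E(w_IF)$. The complex $P_\varnothing$ is a projective generator. In particular,
$$
\O\bG^Fe_\cc\sim_\der E(w_IF)\qquad\text{and}\qquad\O\bG^Fe_\cc\sim_\Mor E(F).
$$
\end{Theorem}

\begin{proof}
Put $\theta:=\Ad(\De_{w_I})F_*$. By (\ref{EInner}) and Theorem \ref{TEZ}, there is an equivalence
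$$
\Tr(\cH,\theta)\simeq\Perf(\O\bG^Fe_\cc),\qquad\tr T_0\mapsto P_I.
$$
Since $T_0$ generates $\cH$, the complex $P_I$ generates the right hand side.

By Lemma \ref{LTilt}, Proposition \ref{PFormal} applies to $(\cH,\theta,\cT)$. By Lemma \ref{LV}, we have isomorphisms of monoidal functors
$$
\V\circ\theta\ \cong\ \Ad(R_{w_I})\circ F\circ\V\ \cong\ (w_IF)\circ\V.
$$
So Proposition \ref{PSoergel} gives $\hTr(\cT,\theta)\simeq\hTr(\cS,w_IF)$. Hence the complex $C:=R\Hom(P_I,P_I)$ has no cohomology in positive degrees, and $H^0(C)^{\rm op}\cong E(w_IF)$.

The algebra $\O\bG^Fe_\cc$ is symmetric and $P_I$ is perfect. So $C$ is a perfect complex over $\O$, isomorphic to its dual $R\Hom_\O(C,\O)$. Its minimal free model lies in degrees $\leq0$, and by self-duality also in degrees $\geq0$. Thus $C$ is a free module in degree zero.

Therefore $P_I$ is a tilting complex, and \cite{Ri} gives the derived equivalence. By Theorem \ref{TEZ}, $P_\varnothing$ is a projective module.
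\end{proof}

\subsection{Reduction to unipotent blocks}
For $\chi\in\cc$ put
$$
\Phi_\chi:=\{\al\in\Phi\mid\chi(\al^\vee)=1\},\qquad\Phi_\chi^+:=\Phi_\chi\cap\Phi^+.
$$
Call $w\in W$ {\em $\chi$-minimal} if $w(\Phi_\chi^+)=\Phi_{w\chi}^+$. Every coset $wW(\Phi_\chi)$ contains exactly one such element. If $w$ is $\chi$-minimal and $v$ is $w\chi$-minimal, then $vw$ is $\chi$-minimal.

Assume in this subsection that the stabilizer of $\chi$ is $W(\Phi_\chi)$. This says that the corresponding semisimple element of $\bG^*$ has connected centralizer. Let $\cS_\chi$ be the category $\cS$ for the root system $\Phi_\chi$, the lattice $Y$ and the trivial character. It consists of bimodules over $\O[[Y_\ell]]=R1_\chi$.

\begin{Lemma}\label{LEndo}
If $w$ is $\chi$-minimal, then $R_w1_\chi\in\cS$. Moreover, $1_\chi\cS1_\chi=\cS_\chi$.
\end{Lemma}

\begin{proof}
Let $s\in S$ and $\eta\in\cc$. If $\al_s\notin\Phi_\eta$, then $s$ is $\eta$-minimal and $B_s1_\eta=R1_\eta\oplus R_s1_\eta$. If $\al_s\in\Phi_\eta$, then $s\eta=\eta$ and $\al_s$ is simple in $\Phi_\eta^+$.

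Let $w\neq1$ be $\chi$-minimal, and choose $s$ with $w\al_s<0$. Then $\al_s\notin\Phi_\chi$, and $ws$ is $s\chi$-minimal. The first assertion follows by induction on $|w|$.

Let $\beta$ be simple in $\Phi_\chi^+$. We claim that $w\beta$ is simple in $\Phi^+$ for some $\chi$-minimal $w$. If $\beta$ is not already simple in $\Phi^+$, choose $s$ with $\langle\beta,\al_s^\vee\rangle>0$. Then $\al_s\notin\Phi_\chi$, since distinct simple roots of $\Phi_\chi^+$ pair non-positively. So $s\beta$ is simple in $\Phi_{s\chi}^+$ and has smaller height, and the claim follows by induction. Conjugating $B_{w\beta}$ by $R_w1_\chi$ now shows that $B_\beta1_\chi\in\cS$. Thus $\cS_\chi\subseteq1_\chi\cS1_\chi$.

Conversely, $1_\chi(B_{s_1}\otimes\dots\otimes B_{s_r})1_\chi$ is a direct sum of products with two kinds of factors: $R_s1_\eta$ with $\al_s\notin\Phi_\eta$, and $B_s1_\eta$ with $\al_s\in\Phi_\eta$. Move the factors of the first kind to the left. Each product becomes $R_w1_\chi$ times a product of bimodules $B_\beta1_\chi$ with $\beta$ simple in $\Phi_\chi^+$. Here $w$ is $\chi$-minimal and fixes $\chi$, so $w=1$.
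\end{proof}

\begin{proof}[Proof of Theorem C]
Let $\chi\in\cc$ correspond to the given semisimple element. Its centralizer is connected, so its Brou\'e--Michel idempotent is $e_\cc$. Write $F(1_\chi)=1_\eta$, and let $w$ be the $\eta$-minimal element with $w\eta=\chi$. Then $wF=q\,w\sigma$, and $w\sigma$ preserves $\Phi_\chi^+$. The group $\bG_s$ has cocharacter lattice $Y$, root system $\Phi_\chi$ and Frobenius $wF$.

By Lemma \ref{LEndo}, the bimodules $R_v1_\chi$, for $\chi$-minimal $v$, identify $\cS$ with the monoidal category of $\cc\times\cc$ matrices over $\cS_\chi$. Traces are Morita invariant, so $\Tr(\cS,F)$ is the trace of the $\cS_\chi$-bimodule $1_\chi\cS1_\eta$, with right action twisted by $F$. Multiplication on the right by $R_w1_\eta$ identifies $(\cS_\chi)_{wF}$ with this bimodule. Hence
$$
\Tr(\cS,F)\simeq\Tr(\cS_\chi,wF)\qquad\text{in }\mathbf{Add}_1.
$$
By Theorem \ref{TEZ} and the proof of Theorem \ref{TTilting} with $I=\varnothing$, these are the categories of finitely generated projective modules over $\O\bG^Fe_\cc$ and over $\O\bG_s^Fe_1$.
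\end{proof}

\section{$\ell$-adic variation and the main results}

\subsection{Continuity of $E(\phi)$}
For $\phi,\phi'\in\Gamma$, write $\phi\equiv\phi'\pmod{\ell^N}$ if they induce the same permutation of $\cc$ and the same map on $Y_\ell/\ell^NY_\ell$.

\begin{Proposition}\label{PCont}
Let $\phi\in\Gamma$ be regular and let $k\geq1$. There is $N$ such that for all $\phi'\equiv\phi\pmod{\ell^N}$ we have an isomorphism of algebras
$$
E(\phi')/\ell^kE(\phi')\cong E(\phi)/\ell^kE(\phi).
$$
It respects the idempotents of the summands $B_{s_1}\otimes\dots\otimes B_{s_r}$ of $B_0$.
\end{Proposition}

\begin{proof}
Let $\fm$ be the maximal ideal of $Z$, and let $J_\phi\subseteq Z$ be the ideal generated by all $\phi(z)-z$. The left and right actions of $Z$ agree on every object of $\cB$. Taking $g=z\cdot\mathrm{id}_M$ in the relations for (\ref{EhTr}), we see that $J_\phi$ annihilates $E(\phi)$.

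{\sf Step 1.} {\em The ideal $J_\phi+\ell^kZ$ contains $\fm^r$ for some $r$.} Let $x$ be a homomorphism from $R$ to a field which kills $J_\phi$. Then $x\circ\phi$ and $x$ agree on $R^W$, so $x\circ\phi=x\circ w$ for some $w\in W$. Hence $x$ factors through $\O[Y_\ell/(\phi-w)Y_\ell]$, which is finite over $\O$ by regularity. So $R/(J_\phi R+\ell R)$ has dimension zero. As $R$ is finite over $Z$, the same is true of $Z/(J_\phi+\ell Z)$.

Put $\fa:=\fm^{r+1}$. This ideal is $\Gamma$-stable. Let $\Gamma_0$ be the open subgroup of the $\gamma\in\Gamma$ which fix every $s\in S$ and act trivially on the finite sets
$$
Z/\fa,\qquad R/\fa R,\qquad B_s/\fa B_s\quad(s\in S).
$$
Choose $N$ so that $\phi'\equiv\phi\pmod{\ell^N}$ implies $\phi'\in\phi\Gamma_0$.

{\sf Step 2.} {\em The ideal $\fa$ annihilates $E(\phi)/\ell^kE(\phi)$ and $E(\phi')/\ell^kE(\phi')$.} For $\phi$ this is Step 1. We have $J_{\phi'}+\fa=J_\phi+\fa$, so
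$$
\fm^r\subseteq J_{\phi'}+\ell^kZ+\fm^{r+1}.
$$
Nakayama's lemma gives $\fm^r\subseteq J_{\phi'}+\ell^kZ$.

{\sf Step 3.} {\em Let $\cB/\fa$ be obtained from $\cB$ by reducing all morphism spaces modulo $\fa$. Then $\Gamma_0$ acts trivially on $\cB/\fa$.} An element $\gamma\in\Gamma_0$ acts semilinearly on every $M\in\cB$. It acts trivially on $M/\fa M$, which is a tensor product of bimodules $B_s/\fa B_s$. Let $g:M\to M'$ be a morphism in $\cB$. Then $\gamma g\gamma^{-1}-g$ maps $M$ into $\fa M'$. Since $M$ is a free right $R$-module, this difference lies in $\fa\Hom_{-R}(M,M')$. By Proposition \ref{PSoergel}, it lies in $\fa\Hom_\cB(M,M')$.

By Step 2, the two algebras in the statement can be computed from the horizontal traces of $\phi$ and $\phi'$ on $\cB/\fa$. By Step 3, these horizontal traces coincide.
\end{proof}

\subsection{Rigidity of orders}
Say that an order $\Lambda$ has {\em depth at most $d$} if $\ell^d$ annihilates $HH^2(\Lambda,M)$ for all bimodules $M$. This property is Morita invariant. If $\Lambda[1/\ell]$ is semisimple, clearing denominators in a separability idempotent gives such a $d$, valid also after enlarging $\O$. For a direct factor of a group algebra $\O H$ we can take $\ell^d=|H|_\ell$. The following lemma is due to Higman \cite{Hi}.

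\begin{Lemma}\label{LHigman}
Let $\Lambda,\Lambda'$ be orders, with $\Lambda$ of depth at most $d$. Every isomorphism $\Lambda/\ell^{2d+1}\Lambda\to\Lambda'/\ell^{2d+1}\Lambda'$ is congruent modulo $\ell$ to an isomorphism $\Lambda\to\Lambda'$.
\end{Lemma}

\begin{proof}
Let $f:\Lambda\to\Lambda'$ be a linear bijection which is multiplicative modulo $\ell^n$, where $n\geq2d+1$. Then
$$
c(x,y):=\ell^{-n}\big(f(xy)-f(x)f(y)\big)
$$
is a $2$-cocycle with values in $\Lambda'/\ell^n\Lambda'$. So $\ell^dc$ is the coboundary of the reduction of a linear map $h:\Lambda\to\Lambda'$. The map $f+\ell^{n-d}h$ is multiplicative modulo $\ell^{2n-2d}$, and $2n-2d>n$. Iterate and pass to the limit.
\end{proof}

\subsection{Ennola duality}

\begin{proof}[Proof of Theorem A]
Let $\cc$ be an $F$-stable orbit, whose characters have order $m_\cc$. By Theorem \ref{TTilting} with $I=S$, the order $E_\cc(w_0F)$ is derived equivalent to $\O G(q)e_\cc$. It therefore becomes semisimple on inverting $\ell$, and has depth at most $d$ for some $d$. Let $N_\cc\geq1$ be given by Proposition \ref{PCont} for $\phi=w_0F$ and $k=2d+1$.

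Let $q'\equiv-q\pmod{m_\cc\ell^{N_\cc}}$. Then $q'$ is prime to $m_\cc\ell$. On $Y$, the Frobenius $F'=q'(-w_0\sigma)$ of $G^-(q')$ is congruent to $w_0F=q\,w_0\sigma$ modulo $m_\cc\ell^{N_\cc}$. So $\cc$ is $F'$-stable and $F'\equiv w_0F\pmod{\ell^{N_\cc}}$ in $\Gamma$.

The two groups have the same ring $R$ and the same category $\cS$. By Theorem \ref{TTilting} for $G^-(q')$, the algebra $E_\cc(F')$ is an order. Proposition \ref{PCont} and Lemma \ref{LHigman} give $E_\cc(w_0F)\cong E_\cc(F')$. Hence
$$
\O G(q)e_\cc\ \sim_\der\ E_\cc(w_0F)\ \cong\ E_\cc(F')\ \sim_\Mor\ \O G^-(q')e_\cc.
$$
Let $N$ be the largest of the $N_\cc$, and $m$ the least common multiple of the $m_\cc$. The trivial orbit gives (i). The sum over all $\cc$ gives (ii).
\end{proof}

\begin{Remark}
The equivalence extends the classical duality of Deligne--Lusztig characters. Idempotents congruent modulo $\ell$ are conjugate, so it sends $\ch(T*\De_{w_0})$ to the corresponding module $\ch(T)$ for $G^-(q')$, for each product $T$ occurring in $T_0$. By (\ref{ETs}) and (H2), the classes $[\De_w]$ multiply like the elements of $W$, and $[T_s]=1+[\De_s]$. So the class of $e_\cc R\Gamma_c(\mathrm Y(ww_0),\O)$ for $G(q)$ goes to $(-1)^{|w_0|}$ times the class of $e_\cc R\Gamma_c(\mathrm Y(w),\O)$ for $G^-(q')$.
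\end{Remark}

\begin{proof}[Proof of Theorem B]
Take $q'$ so close to $-q$ that Theorem A(i) applies and that $|GL_j(q')|_\ell=|GU_j(q)|_\ell$ for all $j\leq n$. Then $B$ is derived equivalent to a unipotent block $B'$ of $GL_n(q')$, of some weight $d'$. By \cite{FS}, the defect groups of $B$ and $B'$ are Sylow subgroups of $GU_{ed}(q)$ and $GL_{ed'}(q')$. A derived equivalence over $\O$ preserves the order of the defect groups \cite{Br}. Since $|GL_{ej}(q')|_\ell$ increases strictly with $j$, we get $d'=d$. The theorem of Chuang and Rouquier completes the proof.
\end{proof}

\subsection{Dependence on the $\ell$-adic type}

\begin{Lemma}\label{LSimple}
\begin{enumerate}
\item[(i)] An isomorphism between the $\ell$-adic root data of two reductive groups can be composed with an element of the Weyl group so that it matches the sets of simple reflections.
\item[(ii)] If $w\in W$ normalizes $S$, then $w=w_I$ for a union $I$ of connected components.
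\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Identify the two Weyl groups with $W$, and let $S,S'$ be the two sets of simple reflections. The elements of $S'$ are reflections of $Y_\ell$, hence of $Y\otimes\mathbb R$. A product of two distinct ones has order $j\in\{2,3,4,6\}$, so their root lines meet at the angle $\pi/j$. The Coxeter graph of $S'$ is a forest. So we can choose unit vectors on these lines with all angles equal to $\pi-\pi/j$. Their Gram matrix is that of the geometric representation of $(W,S')$. Hence $S'$ is the set of reflections in the walls of a chamber, and is conjugate to $S$.

(ii) The element $w$ preserves each irreducible component of $\Phi$ and permutes the simple roots up to sign. Adjacent simple roots have negative inner product, so the sign is constant on each component. Thus on each component $w$ acts as the identity or as the longest element.
\end{proof}

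\begin{proof}[Proof of Theorem D]
Dual groups have the same order, so by Theorem C we may assume that $s_1=s_2=1$. Then $R=\O[[Y_\ell]]$, and the ideal $a_\al R$ depends only on the line $\Z_\ell\al^\vee$. So $\cS$, $\Gamma$ and the algebras $E(\phi)$ depend only on $\mathbf D$ and on a set $S$ of simple reflections, which we fix.

Let $\Omega$ be the set of the $\phi\in\Gamma$ such that $\det(\phi-w)$ has $\ell$-adic valuation at most $d$ for all $w\in W$. This is a compact set of regular elements. Apply Proposition \ref{PCont} at each of its points, with $k=2d+1$. By compactness there is a single $N\geq2$, depending only on $\mathbf D$ and $d$, such that
\begin{equation}\label{EUniform}
E(\phi)/\ell^{2d+1}E(\phi)\cong E(\phi')/\ell^{2d+1}E(\phi')
\end{equation}
whenever $\phi,\phi'\in\Omega$ are congruent modulo $\ell^N$.

By Lemma \ref{LSimple}(i), we may assume that both groups have $S$ as their set of simple reflections. This does not change the cosets $WF_i$. By hypothesis, $F_2\equiv wF_1\pmod{\ell^N}$ for some $w\in W$.

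Since $N\geq2$, the finite group $W$ embeds in $GL(Y_\ell/\ell^NY_\ell)$. So $F_2$ and $wF_1$ induce the same automorphism of $W$. Both $F_1$ and $F_2$ preserve $S$, so $w$ normalizes $S$. By Lemma \ref{LSimple}(ii), $w=w_I$.

For $v\in W$, the integer $|\det(F_i-v)|$ is the order of a maximal torus of $\bG_i^{F_i}$. Hence $w_IF_1$ and $F_2$ lie in $\Omega$. By Theorem \ref{TTilting}, both $E(w_IF_1)$ and $E(F_2)$ are orders, and $E(F_2)$ has depth at most $d$. By (\ref{EUniform}) and Lemma \ref{LHigman} they are isomorphic. Therefore
$$
\O\bG_1^{F_1}e_1\ \sim_\der\ E(w_IF_1)\ \cong\ E(F_2)\ \sim_\Mor\ \O\bG_2^{F_2}e_1.
$$
In the situation of the last assertion we have $I=\varnothing$, and the first equivalence is also a Morita equivalence.
\end{proof}

\end{document}
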